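\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\Aut{{\rm Aut}}
\def\PGL{{\rm PGL}}
\def\vol{{\rm vol}}
\def\lk{{\rm lk}}
\def\st{{\rm st}}
\newcommand{\ie}{{\it i.e.\/}\ }
\newcommand{\cf}{{\it cf.\/}\ }
\newcommand{\proof}{\noindent\underline{Proof.} }
\newcommand{\done}{\par\noindent $\diamond$\medskip}

\title{The congruence subgroup problem\\ for trees and buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent We solve Lubotzky's congruence subgroup problem for residually
finite lattices acting minimally on trees of bounded degree. Such a
lattice, cocompact or not, has the congruence subgroup property exactly
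when its commensurator is not discrete. We extend the method to
right-angled buildings and to the Davis complexes of right-angled and of
hyperbolic Coxeter groups.
\end{abstract}

\section{Introduction}

Let $\Gamma$ be a lattice in a locally compact group $G$. When $\Gamma$ is
arithmetic, its congruence topology is generated by the subgroups
$\Gamma\cap g^{-1}\Gamma g$, with $g$ in the commensurator of $\Gamma$.
This description makes sense for any $G$, and Lubotzky proposed to study the
resulting congruence subgroup problem for lattices in non-algebraic groups,
beginning with automorphism groups of trees (\cf \cite{Mo}, \cite{LR}).
Mozes \cite{Mo} proved the congruence subgroup property for uniform
lattices in the automorphism group of a regular tree. Le Boudec and Reid
\cite{LR} recently extended his argument to uniform lattices in the
Burger--Mozes groups $U(F)$. To our knowledge, no case of a non-uniform
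tree lattice, or of a lattice in the automorphism group of a hyperbolic
building, has been treated before.

We show that a residually finite lattice acting minimally on a tree $X$, of
bounded degree and with at least three ends, has the congruence subgroup
property if and only if its commensurator is not discrete (Theorem
\ref{trees}). The ambient group can be $\Aut(X)$, or any subgroup defined
by conditions on balls of a fixed radius. When $\Aut(X)$ is not discrete,
the property therefore holds in $\Aut(X)$ for all uniform lattices, all
residually finite non-uniform lattices, and all lattices with dense
commensurator (Corollary \ref{all-trees}).

The proof starts from a single element $c$ of the commensurator which is
trivial on a separating set. The translates of this set cut the space into
pieces arranged along a tree. We apply $c$ on a periodic family of pieces
and the identity on the others. The resulting automorphism lies in the
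commensurator and remembers where the chosen pieces are, and this forces
the congruence kernel to act trivially on finite quotients of the tree.

Since only the pattern of the pieces has to be a tree, the method also
works in higher dimension. We obtain the congruence subgroup property for
the standard lattices of irreducible right-angled buildings (Theorem
\ref{buildings}). We also determine when it holds for an irreducible
Coxeter group, right-angled or hyperbolic, acting on its Davis complex
(Theorem \ref{coxeter}).

\section{Lattices in graphs}

We first fix some terminology on groups of automorphisms of graphs (\cf
\cite{BL}). The letter $X$ denotes a connected simplicial graph of bounded
degree, and also its set of vertices.

\medskip

The group $\Aut(X)$ carries the topology of pointwise convergence. A
subgroup $\Gamma$ is discrete when its vertex stabilizers are finite. It is
a {\em lattice} if, moreover, the sum
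$$ \vol(\Gamma)=\sum_{x\in\Gamma\backslash X} |\Gamma_x|^{-1} $$
is finite, and it is {\em uniform} if $\Gamma\backslash X$ is finite. The
volume is invariant under conjugation, and
$\vol(\Gamma')=[\Gamma:\Gamma']\,\vol(\Gamma)$ for $\Gamma'\subset\Gamma$.
In particular, a lattice has finite index in any discrete group containing
it.

An automorphism $g$ {\em commensurates} $\Gamma$ if
$\Gamma\cap g^{-1}\Gamma g$ has finite index in both $\Gamma$ and
$g^{-1}\Gamma g$.

\begin{lem}\label{basic}
Let $\Gamma$ be a lattice and $g\in\Aut(X)$.
\begin{enumerate}
\item If $gNg^{-1}\subset\Gamma$ for a subgroup $N$ of finite index in
$\Gamma$, then $g$ commensurates $\Gamma$.
\item If $g\notin\Gamma$, there is a finite set $F\subset X$ on which $g$
agrees with no element of $\Gamma$.
\end{enumerate}
\end{lem}

\proof In the first case $gNg^{-1}$ is a lattice, so it has finite index in
$\Gamma$ as well as in $g\Gamma g^{-1}$. In the second case, only finitely
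many elements of $\Gamma$ agree with $g$ at a given vertex, and each of
them differs from $g$ somewhere.
\done

Suppose that a finite set $B(x)\subset X$ containing $x$ is given for every
vertex $x$.

\begin{defn}
A subgroup $G\subset\Aut(X)$ is {\em local}, for the sets $B(x)$, if it
contains every map $X\to X$ that agrees on each $B(x)$ with some element of
$G$.
\end{defn}

If $X$ is a tree and $B(x)$ is the ball of radius $k\geq 1$, such a map is
a covering, hence an automorphism. Thus $\Aut(X)$ is local with $k=1$. The
subgroups that are local for a given $k$ are the closed groups with
property $(P_k)$ of \cite{BEW}, which generalizes the independence property
of Tits \cite{Ti}. They include the groups $U(F)$.

Similarly, let $X$ be the $1$-skeleton of a simply connected polyhedral
complex whose cells are determined by their vertices, and suppose that
$B(x)$ contains the vertices of all cells through $x$. A map which agrees
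with an automorphism of the complex on each $B(x)$ extends to a covering of
the complex by itself, and is therefore an automorphism. So the
automorphism group of the complex is local.

\section{The congruence kernel}

From now on $\Gamma\subset G\subset\Aut(X)$, where $\Gamma$ is a lattice
and $G$ is local. We write $C$ for the group of elements of $G$ that
commensurate $\Gamma$. We write $\hat\Gamma$ for the profinite completion
of $\Gamma$, and $\overline H$ for the closure in $\hat\Gamma$ of the image
of a subset $H\subset\Gamma$. The subset $H$ is {\em separable} if it is
closed in the profinite topology of $\Gamma$.

\begin{defn}
A {\em congruence subgroup} is a subgroup of $\Gamma$ containing the
intersection of finitely many groups $\Gamma\cap g^{-1}\Gamma g$, with
$g\in C$. The lattice has the {\em congruence subgroup property} in $G$ if
every subgroup of finite index is a congruence subgroup. The {\em
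congruence kernel} is
$$ K=\bigcap_{g\in C}\overline{\Gamma\cap g^{-1}\Gamma g}. $$
\end{defn}

The group $K$ is closed and normal in $\hat\Gamma$. By compactness, the
congruence subgroup property is equivalent to $K=1$. For arithmetic groups
one recovers the classical notion (\cite{Mo}, Proposition 1.1). The
property persists if $G$ is replaced by a larger group.

If $C$ is discrete, then $\Gamma$ has finite index in $C$, and so has
finitely many conjugates under $C$. In that case $K$ is open, and the
property fails as soon as $\Gamma$ is infinite and residually finite.

\section{Gluing along trees}

In this section we construct elements of $C$ out of pieces, and we use them
to bound $K$. The description of elements of the commensurator by periodic
data goes back to \cite{LMZ}, and underlies the proof in \cite{Mo}.

\subsection{Tree decompositions}

Let $\Lambda$ be a subgroup of finite index in $\Gamma$. Let $T$ be a tree,
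not necessarily locally finite, on which $\Lambda$ acts without inversions
and with finite quotient. A {\em decomposition} of $X$ over $T$ is a family
of subsets $X_v\subset X$, indexed by the vertices of $T$, such that
$X_{\lambda v}=\lambda X_v$ for $\lambda\in\Lambda$, and
\begin{itemize}
\item[(D1)] for each $x\in X$, the $v$ with $x\in X_v$ are the vertices of
a non-empty subtree;
\item[(D2)] each $B(x)$ is contained in some $X_v$.
\end{itemize}
For an edge $e=[v,w]$ we put $X_e=X_v\cap X_w$. For a subtree $S$ we put
$X_S=\bigcup_{v\in S}X_v$.

\begin{lem}\label{glue}
Let $N\subset\Lambda$ have finite index. Suppose given an element
$c_v\in G$ for each vertex of $T$, and an element $t_{vw}\in\Gamma$ for
each ordered pair of adjacent vertices, with $t_{wv}=t_{vw}^{-1}$ and
\begin{equation}\label{match}
c_v=t_{vw}c_w \quad\text{on } X_v\cap X_w .
\end{equation}
Assume that, for all $n\in N$,
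\begin{equation}\label{equiv}
\theta_v(n):=c_{nv}\,n\,c_v^{-1}\in\Gamma, \qquad
t_{nv,nw}=\theta_v(n)\,t_{vw}\,\theta_w(n)^{-1}.
\end{equation}
Fix a vertex $v_0$, and define $u_v\in\Gamma$ by $u_{v_0}=1$ and
$u_w=u_vt_{vw}$. Then there is an element $g\in C$ with $g=u_vc_v$ on $X_v$
for every $v$.
\end{lem}

\proof The $u_v$ are well defined because $T$ is a tree. By \eqref{match},
the maps $u_vc_v$ and $u_wc_w$ agree on $X_v\cap X_w$ for adjacent $v$ and
$w$. By (D1) they define a map $g:X\to X$. By (D2) and locality, $g\in G$.

For $n\in N$, we have on $X_v$
$$ gn=u_{nv}c_{nv}n=\psi_v(n)\,g, \qquad
\psi_v(n):=u_{nv}\,\theta_v(n)\,u_v^{-1}\in\Gamma. $$
If $w$ is adjacent to $v$, then \eqref{equiv} gives
$$ \psi_w(n)=u_{nv}\,t_{nv,nw}\,\theta_w(n)\,t_{vw}^{-1}\,u_v^{-1}
=\psi_v(n). $$
Thus $\psi_v(n)$ does not depend on $v$, and it equals $gng^{-1}$. Hence
$gNg^{-1}\subset\Gamma$, and $g\in C$ by Lemma \ref{basic}.
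\done

\subsection{Markers}

\begin{defn}
A {\em marker} for the decomposition is an element $c\in C$, not in
$\Gamma$, which agrees on each set $X_e$ with exactly one element $t_e$ of
$\Gamma$.
\end{defn}

Fix a marker $c$. We call $N$ {\em admissible} if it is a normal subgroup
of finite index in $\Lambda$ and $cNc^{-1}\subset\Gamma$. Every subgroup of
finite index in $\Gamma$ contains an admissible subgroup.

\begin{prop}\label{mark}
Let $N$ be admissible, and let $A$ be an $N$-invariant set of vertices of
$T$. There is an element $g\in C$ with the following properties, for every
subtree $S\subset T$.
\begin{enumerate}
\item If all the vertices of $S$ are in $A$, then $g$ agrees on $X_S$ with
an element of $\Gamma c$.
\item If no vertex of $S$ is in $A$, then $g$ agrees on $X_S$ with an
element of $\Gamma$.
\end{enumerate}
\end{prop}

\proof Put $c_v=c$ for $v\in A$, and $c_v=1$ otherwise. For an edge
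$e=[v,w]$, put $t_{vw}=1$ if both ends or neither end lie in $A$. If
$v\in A$ and $w\notin A$, put $t_{vw}=t_e$ and $t_{wv}=t_e^{-1}$. Then
\eqref{match} holds.

The element $\theta_v(n)$ is $cnc^{-1}$ for $v\in A$, and $n$ otherwise. So
\eqref{equiv} reduces to the identity
$$ t_{ne}=(cnc^{-1})\,t_e\,n^{-1}. $$
The right hand side belongs to $\Gamma$, and for $x\in X_e$ it maps $nx$ to
$cnc^{-1}(cx)=c(nx)$. The identity therefore follows from the uniqueness of
$t_{ne}$.

Lemma \ref{glue} now provides $g$. In both cases of the statement, $u_v$
and $c_v$ are constant on $S$.
\done

\subsection{Displacement on quotient graphs}

For admissible $N$, the group $\overline\Lambda$ acts on the finite graph
$N\backslash T$ through its quotient $\Lambda/N$.

\begin{prop}\label{displacement}
There is an integer $D$ such that, for every admissible $N$, each element
of $K\cap\overline\Lambda$ moves each vertex of $N\backslash T$ by a
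distance at most $D$.
\end{prop}

\proof By Lemma \ref{basic}, there is a finite set $F$ on which $c$ agrees
with no element of $\Gamma$. Choose a finite subtree $S$ with
$F\subset X_S$, and a vertex $v_0\in S$. Choose $R$ so that every vertex of
$T$ is within distance $R$ of $\Lambda v_0$. None of these choices depends
on $N$.

Let $A$ be the set of vertices of the translates $nS$, $n\in N$, and let
$g$ be given by Proposition \ref{mark}. On $F$, the element $g$ agrees with
an element of $\Gamma c$, and hence with no element of $\Gamma$.

We claim that $\lambda S$ meets $A$ for every
$\lambda\in\Lambda\cap g^{-1}\Gamma g$. If not, $g$ agrees with some
$\gamma\in\Gamma$ on $X_{\lambda S}\supset\lambda F$. Put
$\gamma'=g\lambda g^{-1}\in\Gamma$. Then $g=\gamma'^{-1}g\lambda$ agrees on
$F$ with $\gamma'^{-1}\gamma\lambda\in\Gamma$, a contradiction. It follows
that $\lambda$ moves the image of $v_0$ in $N\backslash T$ by at most
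$2\,{\rm diam}(S)$.

An element of $K\cap\overline\Lambda$ lies in the closure of
$\Lambda\cap g^{-1}\Gamma g$. It therefore acts on $N\backslash T$ as one
of these elements $\lambda$, and satisfies the same bound. Since
$K\cap\overline\Lambda$ is normal in $\overline\Lambda$, the bound holds at
the image of every vertex in $\Lambda v_0$. We can take
$D=2\,{\rm diam}(S)+2R$.
\done

To exploit the fact that $D$ does not depend on $N$, we pass to quotients
of large girth.

\begin{lem}\label{girth}
Let $Y$ be a finite connected graph of girth greater than $2D+2$. Assume
that all vertices have degree at least $2$, and that some vertex has degree
at least $3$. An automorphism $\sigma$ of $Y$ which moves each vertex by at
most $D$ is the identity.
\end{lem}

\proof For each vertex $y$, choose a path $p_y$ of length at most $D$ from
$y$ to $\sigma y$. Given an edge from $y$ to $y'$, this edge, its image and
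the paths $p_y$, $p_{y'}$ form a closed path of length at most $2D+2$,
which is null-homotopic. Following the lifts of the $p_y$ therefore defines
a lift $\tilde\sigma$ of $\sigma$ to the universal covering tree, and
$\tilde\sigma$ moves each vertex by at most $D$.

Thus $\tilde\sigma$ fixes every end. A vertex of degree at least $3$ is the
center of a triple of ends, so it is fixed. Every other vertex lies on a
ray issuing from this one, so it is fixed as well.
\done

\begin{thm}\label{criterion}
Suppose that a decomposition of $X$ over $T$ admits a marker. Assume that
all vertices of $T$ have degree at least $2$, that some vertex has degree
at least $3$, and that the edge stabilizers $\Lambda_e$ are separable. Then
$$ K\cap\overline\Lambda\subset\overline{\Lambda_e} $$
for every edge $e$ of $T$.
\end{thm}

\proof By separability, two distinct edges of $T$ have distinct images in
$N\backslash T$ once $N$ is small enough. There are finitely many orbits of
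vertices. So, for all sufficiently small admissible $N$, the graph
$N\backslash T$ satisfies the degree conditions of Lemma \ref{girth}. Fix
such an $N$.

Let $E$ be the subgroup of $N$ generated by its vertex stabilizers. It is
normal in $\Lambda$. The group $N/E$ is the fundamental group of the finite
graph $N\backslash T$, and $E\backslash T$ is the universal cover
(\cite{Se2}, I.5.4). The closed paths of length at most $2D+2$ represent
finitely many conjugacy classes in the free group $N/E$. Choose a
characteristic subgroup $N'/E$ of finite index which avoids the non-trivial
ones.

The group $N'$ is admissible, and $N'\backslash T$ is a covering of
$N\backslash T$ of girth greater than $2D+2$. By Proposition
\ref{displacement} and Lemma \ref{girth}, the group
$K\cap\overline\Lambda$ acts trivially on $N'\backslash T$. In particular
it is contained in $\overline{N}\Lambda_e$. The intersection of these
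groups, over all $N$, is $\overline{\Lambda_e}$.
\done

\section{Tree lattices}

In this section $X$ is a tree of bounded degree with at least three ends,
and $G$ is local for the balls of some radius $k$. We assume that $\Gamma$
acts {\em minimally}, \ie that it preserves no proper subtree. Then every
edge lies on the axis of a hyperbolic element of $\Gamma$ (\cf \cite{BL}).
Subdividing each edge once changes neither $\Aut(X)$ nor the hypotheses,
except that $k$ becomes $2k$. We may thus assume that no automorphism
inverts an edge.

Let $e=[x_0,x_1]$ be an edge, $\Lambda\subset\Gamma$ a subgroup of finite
index, and $r\geq k$. Collapse to a point each component of the forest
obtained by deleting from $X$ the edges in $\Lambda e$. This gives a tree
$T$ with a single $\Lambda$-orbit of edges. Let $X_v$ be the
$r$-neighborhood of the component $v$.

The vertices $v$ with $x\in X_v$ form the image in $T$ of the $r$-ball
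about $x$. Hence (D1) holds, and (D2) holds because $r\geq k$. The set
$X_e$ is the intersection of the $r$-balls about $x_0$ and $x_1$. Notice
that it does not depend on $\Lambda$.

\subsection{The congruence subgroup property}

\begin{thm}\label{trees}
Assume that $\Gamma$ is residually finite. Then $\Gamma$ has the congruence
subgroup property in $G$ if and only if its commensurator $C$ is not
discrete.
\end{thm}

\proof We have seen that the condition is necessary. Suppose that $C$ is
not discrete. Fix an edge $e$, and take $r\geq k$ so large that only the
identity of $\Gamma$ fixes $X_e$ pointwise. There is an element $c\neq 1$
of $C$ which fixes $X_e$ pointwise, and then $c\notin\Gamma$.

Consider the decomposition attached to $e$, $r$ and
$$ \Lambda=\Gamma\cap c^{-1}\Gamma c . $$
For $\lambda\in\Lambda$, the element $c$ agrees on $\lambda X_e$ with
$(c\lambda c^{-1})\lambda^{-1}\in\Gamma$. By the choice of $r$, it agrees
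there with no other element of $\Gamma$. Thus $c$ is a marker.

The edge $e$ lies on the axis of a hyperbolic element of $\Gamma$, and a
power of this element lies in $\Lambda$. The axis maps onto a line of $T$
through $e$, so all vertices of $T$ have degree at least $2$. If $T$ were a
line, then $\Lambda$, whose edge stabilizers are finite, would be virtually
cyclic. The tree $X$, being a union of axes, would then be a line too.
Finally, $\Lambda_e$ is finite, hence separable.

Since $K\subset\overline\Lambda$ by the definition of $K$, Theorem
\ref{criterion} gives
$$ K\subset\overline{\Lambda_e}=\Lambda_e\subset\Gamma . $$
So $K$ is a normal subgroup of $\Gamma$ fixing an edge. Its fixed subtree
is $\Gamma$-invariant, hence equal to $X$, and $K=1$.
\done

\subsection{The full automorphism group}

We now take $G=\Aut(X)$. The commensurator of a uniform lattice is dense in
$G$, by a theorem of Bass--Kulkarni \cite{BK} and Liu \cite{Liu}. Density
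is also known for certain non-uniform lattices of Nagao type, by work of
Mozes and of Abramenko--R\'emy (\cf \cite{AR}). Here we only need the
following weaker conclusion.

\begin{lem}\label{twist}
If $\Gamma$ is residually finite and some element $a\neq 1$ of $\Gamma$
fixes an edge, then $C$ is not discrete.
\end{lem}

\proof Let $a$ fix $e=[x_0,x_1]$ and move a vertex $y$, which we may assume
to be on the side of $x_1$. Let $F\subset X$ be finite. A suitable power of
a hyperbolic element whose axis contains $e$ carries $F$ to the side of
$x_0$. After translating $e$ and $y$, and conjugating $a$, we may therefore
assume that $F$ lies on that side.

Choose a finite subtree $S\subset X$ containing $F$, $e$ and $y$. Since
$\Gamma_e$ is finite and $\Gamma$ is residually finite, there is a normal
subgroup $N$ of finite index such that $N_e=1$ and $e$ is the only edge of
$Ne$ in $S$.

Consider the decomposition attached to $e$, $\Lambda=N$ and $r=1$, so that
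$X_e=\{x_0,x_1\}$. Let $v_i$ be the component of $x_i$. Put $c_v=1$ for all
$v$, and
$$ t_{nv_0,nv_1}=nan^{-1}, \qquad n\in N. $$
This is well defined because $N_e=1$, and \eqref{match} and \eqref{equiv}
hold. Lemma \ref{glue} gives an element $g\in C$ equal to the identity on
$X_{v_0}$ and to $a$ on $X_{v_1}$. It fixes $F$ pointwise and moves $y$.
\done

\begin{cor}\label{all-trees}
The lattice $\Gamma$ has the congruence subgroup property in $\Aut(X)$ in
each of the following cases.
\begin{enumerate}
\item $\Gamma$ is uniform and $\Aut(X)$ is not discrete.
\item $\Gamma$ is non-uniform and residually finite.
\item $\Aut(X)$ is not discrete and $C$ is dense in it.
\end{enumerate}
A uniform lattice does not have the property when $\Aut(X)$ is discrete.
\end{cor}

\proof A uniform lattice is virtually free, hence residually finite. So the
first case and the last assertion follow from Theorem \ref{trees} and the
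density theorem just quoted.

The vertex stabilizers of a non-uniform lattice have unbounded orders. As
the degree is bounded, some edge stabilizer is non-trivial. Lemma
\ref{twist} and Theorem \ref{trees} give the second case.

In the third case it suffices to prove residual finiteness. The discrete
group $\bigcap_{g\in C}g^{-1}\Gamma g$ is normalized by $C$, hence by
$\Aut(X)$. The group $\Aut(X)$ acts minimally. It fixes no end, since a
discrete group which fixes an end and contains a hyperbolic element is
virtually cyclic. By \cite{Ti}, Th\'eor\`eme 4.5, every non-trivial normal
subgroup of $\Aut(X)$ then contains the open subgroup generated by the edge
fixators, which is not discrete. So the above intersection is trivial.
\done

It is instructive to compare the two ambient groups available for an
arithmetic lattice of rank one. The non-uniform lattice $\PGL_2(\F_q[t])$
is residually finite. By Corollary \ref{all-trees}, it has the congruence
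subgroup property in the automorphism group of its Bruhat--Tits tree. In
the algebraic group, on the contrary, its congruence kernel is infinite
(\cf \cite{Se1}). The same contrast occurs for the cocompact arithmetic
lattices of $\PGL_2(\Q_p)$, which are virtually free and have dense
commensurator. Thus locality of $G$ cannot be dropped from Theorem
\ref{trees}.

\section{Buildings and Davis complexes}

We now let $\Gamma$ be generated by non-trivial finite subgroups
$\Gamma_i$, indexed by a finite set $I$, in one of two ways. Either
$\Gamma$ is the {\em graph product} of the $\Gamma_i$ along a graph with
vertex set $I$, so that adjacent groups commute, or $\Gamma$ is a Coxeter
group and the $\Gamma_i$ are generated by the simple reflections. The
right-angled Coxeter groups belong to both families. We use \cite{Da},
\cite{Ha} and \cite{Sh} for the standard facts about them.

For $J\subset I$, let $\Gamma_J$ be the subgroup generated by the
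$\Gamma_j$, $j\in J$. We say that $\Gamma$ is {\em irreducible} if $I$ has
no partition into two non-empty subsets which generate commuting subgroups.

Let $X$ be the Cayley graph of $\Gamma$ for the non-trivial elements of the
$\Gamma_i$. The group $\Gamma$ acts on it by left multiplication, as a
uniform lattice. We put
$$ B(x)=\bigcup_{\Gamma_J\ {\rm finite}} x\Gamma_J . $$

For a graph product, $X$ is the chamber graph of a right-angled building.
We let $G$ be the group of automorphisms which preserve the types $i$ of
the edges. Filling the triangles within each coset of a $\Gamma_i$, and the
commutation squares, makes $X$ simply connected. It follows that $G$ is
local. For a Coxeter group, $X$ is the $1$-skeleton of the Davis complex.
We let $G$ be the automorphism group of this complex, which is local as
well.

\subsection{Standard subgroups}

A graph product of finite groups is residually finite. It retracts onto
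$\Gamma_J$ by the map $\rho_J$ which kills the other factors, so $\Gamma_J$
is separable.

In a hyperbolic Coxeter group the $\Gamma_J$ are quasiconvex, and all
quasiconvex subgroups are separable \cite{HW}. In a hyperbolic group with
the latter property, the product of any two quasiconvex subgroups is
separable \cite{Mi}.

\begin{lem}\label{core}
Let $\Gamma$ be irreducible, and either a graph product or a hyperbolic
Coxeter group. A normal subgroup $M$ of $\hat\Gamma$ which is contained in
$\overline{\Gamma_J}$, for some $J\neq I$, is trivial.
\end{lem}

\proof Take $J$ minimal, and suppose that it is not empty. By
irreducibility, there is an index $t\notin J$ such that the set
$$ J'=\{j\in J:\ \Gamma_j \text{ commutes with } \Gamma_t\} $$
is a proper subset of $J$. Fix $a\neq 1$ in $\Gamma_t$, and let $x\in M$.
Both $x$ and $axa^{-1}$ lie in $\overline{\Gamma_J}$. We show that
$x\in\overline{\Gamma_{J'}}$, which contradicts minimality.

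Suppose first that $\Gamma$ is a graph product. Applying the continuous
extension of $\rho_J$ gives $axa^{-1}=x$. Let $q:\Gamma_J\to Q$ be any
finite quotient, and let $\Omega=Q/q(\Gamma_{J'})$. Define a homomorphism
$$ f:\Gamma\to \Gamma_t^{\Omega}\rtimes Q $$
as follows. It is $q$ on $\Gamma_J$, it identifies $\Gamma_t$ with the
factor at the base point of $\Omega$, and it kills the remaining
$\Gamma_i$. The defining relations are respected because $q(\Gamma_{J'})$
fixes the base point. Now $f(x)\in Q$ commutes with $f(a)$, so it fixes the
base point, \ie $f(x)\in q(\Gamma_{J'})$. As $q$ is arbitrary,
$x\in\overline{\Gamma_{J'}}$.

Suppose next that $\Gamma$ is a hyperbolic Coxeter group. Put $H=\Gamma_J$
and $H'=a\Gamma_Ja$. Then $H\cap H'=\Gamma_{J'}$ (\cf \cite{Da}, \S 5.3),
and $x\in\overline H\cap\overline{H'}$. We conclude by a known argument
with double cosets (\cf \cite{Mi2}).

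Let $N$ be a normal subgroup of finite index in $\Gamma$, and put
$H_0=(H'\cap N)\Gamma_{J'}$. This group has finite index in $H'$, so it is
quasiconvex, and $x\in h\overline{H_0}$ for some $h\in H'$. Then
$h\in\overline H\,\overline{H_0}=\overline{HH_0}$. By separability,
$h=h_1h_0$ with $h_1\in H$ and $h_0\in H_0$. Here
$h_1\in H\cap H'\subset H_0$, so $h\in H_0$. Therefore
$x\in\overline{H_0}\subset\overline N\,\Gamma_{J'}$. As $N$ is arbitrary,
$x\in\overline{\Gamma_{J'}}$.
\done

For $s\in I$, let $\st(s)$ be the set of $t\in I$ such that
$\Gamma_{\{s,t\}}$ is finite, and let $\lk(s)=\st(s)\setminus\{s\}$. The
presentation of $\Gamma$ gives a splitting
\begin{equation}\label{amalgam}
\Gamma=\Gamma_{\st(s)}*_{\Gamma_{\lk(s)}}\Gamma_{I\setminus\{s\}} .
\end{equation}

\begin{prop}\label{star}
Let $\Gamma$ be as in Lemma \ref{core}. Suppose that $\Gamma_{\lk(s)}$ has
index at least $3$ in $\Gamma_{I\setminus\{s\}}$. Suppose also that there
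is an element $c\neq 1$ of $C$ which fixes the vertex $1$ and satisfies
\begin{equation}\label{cstar}
c(\gamma w)=c(\gamma)\,w \qquad
(\gamma\in\Gamma,\ w\in\Gamma_{\st(s)}).
\end{equation}
Then $\Gamma$ has the congruence subgroup property in $G$.
\end{prop}

\proof Take $\Lambda=\Gamma$, and let $T$ be the Bass--Serre tree of
\eqref{amalgam}. Put
$$ X_v=\left\{\begin{array}{ll}
\gamma\Gamma_{\st(s)} & \text{for } v=\gamma\Gamma_{\st(s)},\\[1mm]
\gamma\Gamma_{I\setminus\{s\}}\Gamma_{\st(s)} &
\text{for } v=\gamma\Gamma_{I\setminus\{s\}} .
\end{array}\right. $$
A point $x$ lies in $X_v$ exactly when $v$ is the vertex $x\Gamma_{\st(s)}$
or one of its neighbors. This gives (D1). If $\Gamma_J$ is finite, then $J$
is contained in $I\setminus\{s\}$ or in $\st(s)$. This gives (D2).

The sets $X_e$ are the cosets $\gamma\Gamma_{\st(s)}$. By \eqref{cstar},
$c$ agrees on such a coset with left multiplication by
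$c(\gamma)\gamma^{-1}$. Since $\Gamma$ acts freely on $X$, this element is
unique, and $c\notin\Gamma$. So $c$ is a marker.

The two kinds of vertices of $T$ have degree at least $2$ and at least $3$,
respectively, and $\Gamma_{\lk(s)}$ is separable. Theorem \ref{criterion}
gives $K\subset\overline{\Gamma_{\lk(s)}}$. Hence $K=1$ by Lemma
\ref{core}.
\done

\subsection{Right-angled buildings}

The commensurator of a graph product in the automorphism group of its
building is dense, by Haglund \cite{Ha} and Kubena--Thomas \cite{KT}. We
need only one of its elements, which can be written down explicitly.

\begin{thm}\label{buildings}
Let $\Gamma$ be an irreducible graph product of at least two finite groups,
one of which has order at least $3$. Then $\Gamma$ has the congruence
subgroup property in the group of type-preserving automorphisms of its
building.
\end{thm}

\proof Let $|\Gamma_i|\geq 3$. By irreducibility there is an index $s$ with
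$i\notin\st(s)$. The group $\Gamma_i$ lies in $\Gamma_{I\setminus\{s\}}$
and meets $\Gamma_{\lk(s)}$ trivially. So the condition on the index in
Proposition \ref{star} holds.

Let $\rho:\Gamma\to\Gamma_i$ be the retraction, and let $\pi$ be a
non-trivial permutation of $\Gamma_i$ fixing $1$. Given a word
$a_1\cdots a_n$ in the elements of the groups $\Gamma_j$, put
$h_m=\rho(a_1\cdots a_m)$, with $h_0=1$, and
$$ c(a_1\cdots a_n)=a_1'\cdots a_n', \qquad
a_m'=\left\{\begin{array}{ll}
\pi(h_{m-1})^{-1}\pi(h_m) & \text{if } a_m \text{ has type } i,\\
a_m & \text{otherwise.}
\end{array}\right. $$
The result is unchanged when we delete a trivial letter, multiply two
consecutive letters of the same type, or exchange two consecutive letters
of adjacent types. Thus $c$ is a well defined map $\Gamma\to\Gamma$.

We have $\rho\circ c=\pi\circ\rho$, so the same construction for $\pi^{-1}$
gives the inverse of $c$. The map $c$ carries each coset $\gamma\Gamma_j$
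onto $c(\gamma)\Gamma_j$, hence $c\in G$. For $\lambda\in\ker\rho$ we have
$c(\lambda\gamma)=c(\lambda)c(\gamma)$. So $c$ conjugates $\ker\rho$ into
$\Gamma$, and $c\in C$.

Finally, $c$ restricts to $\pi$ on $\Gamma_i$, so it fixes $1$ and is not
the identity. It satisfies \eqref{cstar} because $i\notin\st(s)$.
Proposition \ref{star} applies.
\done

\subsection{Coxeter groups}

When all the $\Gamma_i$ have order two, the marker comes from a symmetry of
the Coxeter diagram. The first part of the next proof is the criterion for
non-discreteness of Haglund and Paulin \cite{HP}.

\begin{thm}\label{coxeter}
Let $\Gamma$ be an infinite irreducible Coxeter group which is right-angled
or hyperbolic, and let $G$ be the automorphism group of its Davis complex.
Then $\Gamma$ has the congruence subgroup property in $G$ if and only if
$G$ is not discrete.
\end{thm}

\proof The condition is necessary, since $\Gamma$ is residually finite.
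Assume that it holds, and identify $I$ with the set of simple reflections.

An element $g\in G$ induces at each vertex $x$ an automorphism $\sigma_x$
of the Coxeter diagram, by $g(xs)=g(x)\sigma_x(s)$. The automorphisms
$\sigma_x$ and $\sigma_{xs}$ agree on $\st(s)$, as one sees on the edge
$[x,xs]$ and on the polygons containing it. Only finitely many elements of
$G$ fix the vertex $1$ and have $\sigma_x$ independent of $x$. As $G$ is
not discrete, we can find $g$, $x$ and $s$ for which
$\phi=\sigma_x^{-1}\sigma_{xs}$ is non-trivial. This diagram automorphism
fixes $\st(s)$ pointwise.

Let $c$ be the automorphism of $\Gamma$ induced by $\phi$. It acts on the
Davis complex, normalizes $\Gamma$, fixes $1$, and satisfies \eqref{cstar}.
Choose $t\in I$ with $\phi(t)\neq t$. Neither $t$ nor $\phi(t)$ lies in
$\st(s)$, so $1$, $t$ and $\phi(t)$ represent three distinct cosets of
$\Gamma_{\lk(s)}$ in $\Gamma_{I\setminus\{s\}}$. Proposition \ref{star}
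applies.
\done

We do not know whether Lemma \ref{core}, and with it Theorem
\ref{coxeter}, holds for all infinite irreducible Coxeter groups.

\subsection{Other uniform lattices}

For hyperbolic right-angled buildings, the results extend beyond the
standard lattice. Let $\Delta$ be the building of a graph product, with its
structure of ${\rm CAT}(0)$ cube complex. If the defining graph has no
induced cycle of length $4$, then any two uniform lattices in
$\Aut(\Delta)$ are commensurable up to conjugacy (\cite{Sh}, Corollary
1.9).

We also use Lemma 2.8 of \cite{LR}. It states that the congruence subgroup
property passes from $\Gamma$ to any commensurable group without
non-trivial finite normal subgroups, under two conditions. All groups
commensurable with $\Gamma$ must be residually finite and virtually
torsion-free, and the torsion-free ones must have torsion-free profinite
completions.

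\begin{cor}
Let $\Gamma$ be a graph product as in Theorem \ref{buildings}, or an
irreducible right-angled Coxeter group whose Davis complex has non-discrete
automorphism group. Assume that the defining graph has no induced cycle of
length $4$. Then every uniform lattice in $\Aut(\Delta)$ without
non-trivial finite normal subgroups has the congruence subgroup property in
$\Aut(\Delta)$.
\end{cor}

\proof The group $G$ acts on $\Delta$. By Theorems \ref{buildings} and
\ref{coxeter}, $\Gamma$ has the property in $\Aut(\Delta)$. After a
conjugation, the given lattice is commensurable with $\Gamma$.

The groups commensurable with $\Gamma$ are virtually compact special
\cite{Sh}. They are therefore residually finite, virtually torsion-free,
and good in the sense of Serre \cite{Sch}. The torsion-free ones have
finite cohomological dimension. By goodness, so do their profinite
completions, which are consequently torsion-free. The lemma of \cite{LR}
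now gives the result.
\done

This applies in particular to Bourdon's buildings, for which the defining
graph is a cycle of length at least $5$ and the $\Gamma_i$ have order at
least $3$.

\end{document}
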